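\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{{\mathbf R}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\cJ}{{\mathcal J}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\bd}{{\mathbf d}}
\newcommand{\br}{{\mathbf r}}

\title[Maximum Principle and Almost Splitting]{A Quantitative Strong Maximum Principle for Lorentzian Distance Functions with Applications to Almost Splitting Theorems}
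\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A quantitative strong maximum principle is proved for Lorentzian distance functions under a lower bound on the timelike Ricci curvature alone. It yields a Lorentzian Cheeger--Colding theorem: outside a set of small relative volume, both the Lorentzian splitting theorem and the warped product splitting theorem of Andersson, Galloway and Howard are stable.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

The Lorentzian splitting theorem of Eschenburg, Galloway and Newman \cite{Esch,Gal,New} is the basic rigidity theorem for spacetimes obeying the strong energy condition. Andersson, Galloway and Howard \cite{AGH} traced this rigidity to a strong maximum principle for rough spacelike hypersurfaces, which forces the two Busemann functions of a line to share a level set. With the same principle they proved that a globally hyperbolic spacetime with $\Ric\ge n-1$ on timelike unit vectors and a line of length $\pi$ is a warped product $-dt^2+\cos^2(t)g_N$.

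In Riemannian geometry the corresponding theorems are stable. This is the work of Abresch and Gromoll \cite{AG} and Cheeger and Colding \cite{CC}, and the structure theory of manifolds with lower Ricci bounds rests on it. The Lorentzian proofs give no such information. The operators they use, the mean curvature operator in \cite{AGH} and the $p$-d'Alembertian in \cite{BGMOS}, are known to be uniformly elliptic only in a neighborhood of the line whose size is not controlled.

The first stability theorem for spacetimes was obtained recently by Gigli, Graf, McCann, Ohanyan, Woolgar and Zanardini \cite{GGMOWZ}. Under a bound on the timelike \emph{sectional} curvature they show that causal diamonds along a long maximizing segment are close to diamonds in a product. They also show that this conclusion is false under a Ricci bound. It fails for Schwarzschild spacetimes of small mass.

We prove that under a Ricci bound the failure is confined to a set of small relative volume, in which no observer can spend more than a short proper time. The analytic result is Theorem~\ref{thm:max}, a quantitative strong maximum principle for the distance functions from the two ends of a long, almost maximizing curve. The geometric result is Theorem~\ref{thm:split}. It states that the rest of the diamond is almost isometric to a diamond in a product $\R\times X$, where $X$ is a proper geodesic space. The same theorem covers warped products, and gives the stability of the theorem of \cite{AGH} (Corollary~\ref{cor:warp}). No sectional curvature bound and no volume or non-collapsing hypothesis is needed, so the results apply in particular to vacuum spacetimes.

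\section{The Quantitative Maximum Principle}

Spacetimes are smooth, of dimension $n\ge3$ and signature $+,\dots,+,-$. The Lorentzian distance is $d$, with $d(x,y)=0$ unless $x\ll y$, and $J(x,y):=J^+(x)\cap J^-(y)$. We refer to \cite{BEE} for causal theory. For $\kappa\in[0,1]$ and $R>0$ set
$$
f(t):=\cos\kappa t,\qquad t_R:=\kappa^{-1}\arctan(\kappa R),
$$
so that $f=1$ and $t_R=R$ when $\kappa=0$. Products correspond to $\kappa=0$ and warped products to $\kappa=1$. The other values arise by rescaling.

\begin{definition}\label{setup}
A {\bf setup} with parameters $\kappa\in[0,1]$, $\delta>0$ and $\Delta\ge0$ consists of
\begin{enumerate}
\item a globally hyperbolic spacetime $(M,g)$ with $\Ric(X,X)\ge(n-1)(\kappa^2-\delta^2)$ for all timelike unit vectors $X$;
\item a future directed, piecewise smooth timelike curve $\gamma:[-L,L]\to M$ of speed at least one, where $L=t_{1/\delta}$, whose endpoints $p,q$ satisfy $d(p,q)=2L+\Delta$.
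\end{enumerate}
We put $B_R:=J(\gamma(-t_R),\gamma(t_R))$. The {\bf excess} is the nonnegative function
$$
e(x):=d(p,q)-d(p,x)-d(x,q),\qquad x\in J(p,q).\qed
$$
\end{definition}

\begin{thm}[Quantitative Maximum Principle]\label{thm:max}
Given $n$, $R\ge1$ and $\e>0$ there are $K,\delta_0>0$ such that every setup with $\delta,\Delta\le\delta_0$ satisfies
$$
\vol\bigl\{x\in B_R: e(x)>K(\delta+\sqrt\Delta)\bigr\}\le\e\vol(B_R).
$$
\end{thm}

\begin{remark}
When $\gamma$ is a line, the excess becomes the sum of the two Busemann functions, and its vanishing is the key step in the splitting theorems. Theorem~\ref{thm:max} is the counterpart of the Riemannian excess estimates of \cite{AG} and \cite{CN}. For $\Delta=0$ the order $\delta$ is optimal, as Minkowski space shows. The exceptional set is needed. In the Schwarzschild example of \cite{GGMOWZ} the diamond contains points so near the horizon that their excess does not tend to zero with the mass.~\qed
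\end{remark}

\subsection{Outline of the Proof}

The excess is an approximate supersolution of the wave equation, and its gradient is spacelike or zero. Integration by parts therefore gives an energy estimate, as if the equation were elliptic (Lemma~\ref{energy}). To use it we must control the boosts between different families of geodesics. This would be possible if the Hessian of $d(p,\cdot)$ were controlled in $L^1$. The Raychaudhuri equation just fails to give this, by a logarithmic divergence near the cut locus.

We repair the gradient of $d(p,\cdot)$ on a small set, in the spirit of Lipschitz truncation \cite{AF}. In \S\ref{sec:fol} we construct hypersurfaces of prescribed mean curvature that follow the level sets of $d(p,\cdot)$ as far as a bound $1/\lambda$ on the mean curvature allows. (Auxiliary maximal hypersurfaces were already used in \cite{Gal}.) From their normals we obtain in \S\ref{sec:field} a timelike unit field $T$ which, where $e\le\lambda$, almost satisfies the equation of $\partial/\partial t$ in the model. Most geodesics then keep a bounded boost relative to $T$ as long as the excess along them is small. This replaces uniform ellipticity. In \S\ref{sec:proof} we run finitely many steps of De Giorgi's iteration \cite{DG} to pass from one scale to the next, and induct upward over the scales.

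\subsection{Conventions and Comparison Estimates}

From now on $R\ge2$ is an integer, except in the symbols $t_R$ and $B_R$. Constants $C$ depend only on $n$ and $R$, and constants $C_h$ also on a length $h$. The letter $R'$ denotes a larger integer depending only on $R$. We take $\delta$ and $\Delta$ small in terms of $n$ and $R$. Integrals over subsets of $M$ refer to the volume $|\cdot|$ normalized by $|B_1|=1$.

An {\bf observer} is a future pointing timelike unit vector. For observers put $\Gamma(X,Y):=-g(X,Y)\ge1$. Then $\Gamma(X,Y)\le2\Gamma(X,Z)\Gamma(Z,Y)$. The norm of $g+2X^\flat\otimes X^\flat$ is $|\cdot|_X$, and derivatives of an observer field $X$ are measured in this norm. Mean curvature means the divergence of the future unit normal.

Let $x\in J(p,q)$ and $\rho_x:=d(x,\cdot)$. On $I^+(x)$ this function is locally Lipschitz, and it is smooth off the cut locus, a closed null set \cite{BEE,McC,TG}. The observer field $Z_x:=-\nabla\rho_x$ is tangent to the maximal geodesics from $x$. We call these {\bf radial}, and stop them at the cut point or on leaving $J^-(q)$. In polar coordinates the volume is $\cJ(r,\xi)\,dr\,d\xi$. Since $\delta r\le3$, the usual comparison theorem \cite{TG} gives
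\begin{equation}\label{bishop}
\dv Z_x=\partial_r\log\cJ\le (n-1)\delta\coth\delta r\le m/r,\qquad m:=4(n-1).
\end{equation}
Likewise a spacelike hypersurface has mean curvature at most $m/\rho_x$ at an interior maximum of $\rho_x$. Integration by parts in $r$ shows that upper bounds for $\dv Z_x$ persist across the cut locus in the sense of distributions.

For $x\ll y$ let $\sigma_{xy}:[0,1]\to M$ be the maximal geodesic, which is unique for almost all $y$. By (\ref{bishop}), $\cJ/r^m$ is nonincreasing, so for $F\ge0$
\begin{equation}\label{contract}
\int F(\sigma_{xy}(t))\,dy\le t^{-m-1}\int F .
\end{equation}
Otherwise geodesics are parameterized by proper time. The time duals of these facts hold for $\rho^y:=d(\cdot,y)$ and $Z^y:=\nabla\rho^y$. We often use the symmetry
\begin{equation}\label{sym}
d\rho_x(Z_y)=\Gamma(Z_x,Z_y)=d\rho_y(Z_x)
\end{equation}
and its variants. It shows that the integral of $\Gamma(Z_x,Z_y)$ along a radial geodesic from $x$ is just the increase of $\rho_y$.

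Set
$$
v:=\rho_p-\tfrac12d(p,q),\quad u:=\tfrac12d(p,q)-\rho^q,\quad V:=Z_p,\quad U:=Z^q .
$$
Then $e=u-v$, and both $u$ and $v$ increase by at least $d(x,y)$ from $x$ to $y\ge x$. Along $\gamma$ we have $t-\Delta/2\le v\le u\le t+\Delta/2$. For an observer $X$,
\begin{equation}\label{de}
de(X)=\Gamma(X,U)-\Gamma(X,V),\qquad \theta^2:=g(\nabla e,\nabla e)=2\bigl(\Gamma(U,V)-1\bigr)\ge0 .
\end{equation}
Put $E_s:=\{e\le s\}$ and $S_R:=\{v\ge-t_R,\ u\le t_R\}$. The slab $S_R$ is compact and causally convex. With $a:=f'/f$, there is $C_0=C_0(n,R)$ for which
\begin{equation}\label{mu}
\mu_V:=(n-1)a(v)+C_0\delta-\dv V,\qquad \mu_U:=\dv U-(n-1)a(u)+C_0\delta
\end{equation}
are nonnegative measures near $S_R$. To see this, apply the second variation formula to the last stretch of length $\ell=L+v$ of a radial geodesic from $p$, with test function $j(r)=\sin\kappa r/\sin\kappa\ell$. It gives
\begin{equation}\label{secvar}
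\dv V\le(n-1)\Bigl(\kappa\cot\kappa\ell+\delta^2\int_0^\ell j^2\Bigr).
\end{equation}
Here $j\le C$ and $\ell\le2/\delta$, and $\kappa\cot\kappa\ell=a(v)+O(\delta)$ because $\kappa\cot\kappa L=\delta$. The case of $U$ is dual.

For $z\in S_R$ let $\alpha_z$ be a maximal geodesic from $p$ to $z=\alpha_z(0)$ followed by one from $z$ to $q$. Along $\alpha_z$ we have $e\le e(z)$. With $h_R:=1/(20R^2)$ we have $\alpha_z(t)\in S_{R+1}$ for $|t|\le4h_R$.

Finally, let $K_R$ be the compact set of endpoints of chains $\gamma(0)=z_0,z_1,\dots,z_k$ in $S_R$ with $k\le R$, in which consecutive points are causally related in either order. Note that $B_R\subset K_{R+1}$.

\subsection{Some Volume Lemmata}

A doubling property for diamonds is proved in \cite{CGS} under both Ricci and sectional curvature bounds. We need the following comparison, which uses only (\ref{bishop}).

\begin{lemma}\label{doubling}
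Let $x'\ll y'$ lie in $J(p,q)$ and put $h=d(x',y')$. If $A\subset J(p,x')$ and $d(x,y')\le b$ for all $x\in A$, then
$$
|A|\le C(n)(b/h)^{2m+2}|J(x',y')| .
$$
The time dual statement also holds.
\end{lemma}

\begin{proof}
Put $H_k:=I^-(y')\cap\{\rho_{x'}>r_k\}$, where $r_0=h/2$ and $r_k\nearrow h$ is defined by $|H_k|=2^{-k}|H_0|$. Fix $k$ and put $l=r_{k+1}-r_k$. Let $\psi$ be the function of $\rho_{x'}$ that rises linearly from $0$ to $1$ on $[r_k+l/2,r_{k+1}]$ and is constant on either side. On this interval $\cJ$ is at most $2^m$ times its average over $[r_k,r_k+l/2]$. So (\ref{sym}) and polar coordinates at $x'$ give, for $x\in A$,
$$
\int_{I^-(y')}d\psi(Z_x)\le Cb\,l^{-2}|H_k| .
$$
If $z\in H_{k+1}$ and $\sigma_{xz}(1-t)\notin H_k$, then $\psi\circ\sigma_{xz}$ increases by $1$ on $[1-t,1]$. By (\ref{contract}), for $t\le1/2$ the set of such $z$ has volume at most $Ctb^2l^{-2}|H_k|$. For $t=l^2/(C'b^2)$, with $C'=C'(n)$ large, this is at most $|H_{k+1}|/2$.

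By Fubini's theorem there is then a point $z$ with $\sigma_{xz}(1-t)\in H_k$ for half of the $x\in A$. The dual of (\ref{contract}) gives $|A|/2\le t^{-m-1}|H_k|$, that is,
$$
r_{k+1}-r_k\le Cb\bigl(2^{-k}|H_0|/|A|\bigr)^{1/(2m+2)} .
$$
The left sides add up to $h/2$, and the lemma follows.
\end{proof}

\begin{lemma}\label{cover}
For $x,y\in K_R$ we have $|J(x,y)|\ge C^{-1}d(x,y)^{2m+2}$. The set $K_R$ is covered by at most $C$ diamonds with tips in $K_{R'}$, and $|K_R|\le C$.
\end{lemma}

\begin{proof}
With $h=h_R$ put
\begin{equation}\label{Ppm}
P^+(z):=J(\alpha_z(h),\alpha_z(2h)),\qquad P^-(z):=J(\alpha_z(-2h),\alpha_z(-h)).
\end{equation}
If $z\le z'$ in $S_R$, then $|P^-(z)|$ and $|P^+(z')|$ are comparable, by Lemma~\ref{doubling} and its dual. So are $|B_1|$ and $|P^+(\gamma(t_1))|$. Following chains we get $C^{-1}\le|P^\pm(z)|\le C$ on $K_R$. Lemma~\ref{doubling} with $A=P^-(x)$ now gives the first claim.

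For $x\in K_R$ the dual lemma gives $|J^+(x)\cap S_{R+1}|\le C$. So a maximal family of points $z_i\in J^+(x)\cap S_R$ with disjoint $P^+(z_i)$ has at most $C$ members. By maximality the diamonds $J(x,\alpha_{z_i}(2h))$ cover $J^+(x)\cap S_R$. The same holds for pasts. A point causally related to a point of $J(x,y)$ lies in $J^+(x)$ or $J^-(y)$, so the remaining claims follow by induction on the length of the chain.
\end{proof}

The second part of the next lemma is the analogue of the segment inequality of \cite{CC}.

\begin{lemma}\label{flux} Let $F\ge0$ be measurable.
\begin{enumerate}
\item If $F$ vanishes off $K_R$ and has integral at most $b$ along almost every radial geodesic from $p$, then $\int F\le Cb$. The same holds, with $C_h$ for $C$, for radial geodesics from $x\in K_R$ if $F$ vanishes off $S_R\cap\{\rho_x\ge h\}$.
\item $\displaystyle\iint_{x,y\in K_R,\ x\ll y}\Bigl(\int_{\sigma_{xy}}F\Bigr)dx\,dy\le C\int_{K_{R+1}}F$.
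\end{enumerate}
\end{lemma}

\begin{proof}
For (1), bound $\cJ$ by a multiple of its average over the earlier stretch $-t_{R+1}\le v\le-t_R$, respectively $h/2\le r\le h$. That stretch lies in $K_{R+1}$. For (2), apply (\ref{contract}) to the second half of $\sigma_{xy}$ and its dual to the first half.
\end{proof}

\begin{lemma}\label{energy}
For $s\ge\delta$ we have $\int_{K_R\cap E_s}\theta^2\le Cs^2$ and $\mu_V(K_R\cap E_s)\le Cs$.
\end{lemma}

\begin{proof}
It is enough to treat one diamond of the cover. Move its tips outward by $h=h_{R'}$ along the curves $\alpha$, to points $x$ and $y$. Let $\chi:=k(\rho_x)k(\rho^y)$, where $k$ rises smoothly from $0$ to $1$ on $[h/2,h]$. As $g(\nabla\rho_x,\nabla\rho^y)>0$, (\ref{bishop}) gives $\Box\chi\ge-C$ as a distribution. Put $\psi:=s(1-\exp(-e/s))\in[0,s]$. By (\ref{mu}),
\begin{equation}\label{boxe}
\Box e=\dv V-\dv U\le C(e+\delta)-\mu_U-\mu_V .
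\end{equation}
Integrating by parts in both directions,
$$
Cs\ge\int g(\nabla\chi,\nabla\psi)\ge\int\chi\exp(-e/s)\bigl(\theta^2/s+\mu_V-C(e+\delta)\bigr).
$$
Since $(e+\delta)\exp(-e/s)\le2s$, both claims follow.
\end{proof}

\subsection{An Auxiliary Foliation}\label{sec:fol}

We use Bartnik's gradient estimate \cite[Theorem~3.1]{Bar} in the following form. Fix a smooth time function $\vartheta$ with timelike gradient and a compact set. Consider compact spacelike hypersurfaces in this set whose boundary is a given smooth, possibly empty, submanifold of $\{\vartheta=0\}$, and whose mean curvatures are restrictions of functions with a common $C^1$ bound. Then their unit normals lie in a compact subset of the tangent bundle. The estimate serves only to prove existence, and its constants do not enter ours.

Let $\Theta(t):=1/(1+\exp(-t))$.

\begin{lemma}\label{foliation}
There is $\lambda_0(n,R)>0$ with the following property. Let $\delta\le\lambda\le\lambda_0$ and $0<\eta\le\lambda$. There are a number $\Lambda>0$, a causally convex open set $O$ with $K_R\subset O\subset K_{R+4}$, and a smooth function $\tau$ on $O$ with $|\tau|\le C$ and $\nabla\tau=-\nu/N$, where $\nu$ is an observer field and $0<N\le1$. With $\phi:=\tau-v$ and $\zeta:=\Theta(\Lambda\phi)$ they satisfy
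\begin{enumerate}
\item $\phi\ge-\eta$ on $O$, and $\tau\le u+C\lambda$ on $K_R$;
\item $\dv\nu\le C-\zeta/\lambda$ on $K_R$;
\item $\int_\cB|\nabla\nu|\le C\lambda^{-1/2}|\cB|^{3/8}$ for all measurable $\cB\subset O$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{The Dirichlet problem.} The set $\cO:=I^-(K_{R+2})\cap\{v>-t_{R+4}\}\subset K_{R+4}$ is open and causally convex, hence globally hyperbolic. By \cite{BS} it is a product $\R\times S$ with timelike vertical lines, whose first coordinate $\vartheta$ is a time function with timelike gradient and Cauchy level sets. Translate $\vartheta$ and choose $\vartheta_1$ so that $0<\vartheta<\vartheta_1$ on the compact set $J^-(K_{R+1})\cap\{v\ge-t_{R+3}\}$. Then $J^-(K_{R+1})\cap\{\vartheta=0\}$ is compact, and it lies in the interior of a smooth compact domain $\Sigma\subset\{\vartheta=0,\ v<-t_{R+3}\}$. Every point of $K_{R+1}$ lies vertically above the interior of $\Sigma$.

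Choose $\Lambda$ with $1+\log(1/\lambda)\le\eta\Lambda$. On the cylinder $[-1,\vartheta_1+1]\times\Sigma$ choose a smooth $\tilde v$ with $|\tilde v-v|\le\lambda/\Lambda$ and $d\tilde v(X)\ge1$ for all observers $X$. This condition on the differential is convex and holds for $v$ almost everywhere, so $\tilde v$ is obtained by mollifying $v$ and multiplying by a constant close to $1$. For $|\tau|\le t_{R+2}$ put
$$
H_\tau:=C_1+\delta\tilde v+\beta(\vartheta)-\lambda^{-1}\Theta\bigl(\Lambda(\tau-\tilde v)\bigr).
$$
Here $C_1=C_1(n,R)$ is chosen so that $C_1+\delta\tilde v\ge1+m/\rho_p$ on the cylinder. The function $\beta$ is smooth, nondecreasing and zero on $[0,\vartheta_1]$. It is so steep that $H_\tau$ exceeds the mean curvature of the top of the cylinder there, and is less than that of the bottom there.

We seek a spacelike graph $\Sigma_\tau$ over $\Sigma$ with boundary $\partial\Sigma$ and mean curvature $H_\tau$. Let $\nu$ and $A$ denote its normal and second fundamental form. The linearized operator is $\Delta_{\Sigma_\tau}-|A|^2-\Ric(\nu,\nu)-dH_\tau(\nu)$. It is invertible, because
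\begin{equation}\label{potential}
\Ric(\nu,\nu)+dH_\tau(\nu)\ge b:=\lambda^{-1}\Lambda\Theta'\bigl(\Lambda(\tau-\tilde v)\bigr)>0 .
\end{equation}
For large $k$, the function $H_\Sigma+k\vartheta$, where $H_\Sigma$ is the mean curvature of $\Sigma$ extended vertically, has the same positivity and barrier properties, and $\Sigma$ solves the problem for it. Join it linearly to $H_\tau$ and use the method of continuity. Solutions cannot touch the top or bottom. Bartnik's estimate makes the equation uniformly elliptic, and the higher estimates are standard \cite[Chapters~6, 13]{GT}. Continuing also in $\tau$ we get a smooth family $\Sigma_\tau$. Its lapse vanishes on $\partial\Sigma$ and solves
\begin{equation}\label{lapse}
-\Delta_{\Sigma_\tau}N+\bigl(|A|^2+\Ric(\nu,\nu)+dH_\tau(\nu)\bigr)N=b .
\end{equation}
By (\ref{potential}) and the maximum principle, $0<N\le1$ in the interior.

So the interiors of the leaves with $|\tau|<t_{R+2}$ foliate an open set $O$, on which $\tau$ becomes a smooth function. Extended by $\{\vartheta=0\}\setminus\Sigma$, each leaf is a Lipschitz spacelike graph over $S$, and its upper side is a future set. Hence $O$ is causally convex.

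\emph{Proof of (1) and (2).} Suppose the maximum of $v$ on $\Sigma_\tau$ exceeds $\tau$. It is then attained at an interior point with $\vartheta>0$, where $H_\tau\le m/\rho_p$. Thus $\Theta(\Lambda(\tau-\tilde v))\ge\lambda$ there. Since $\Theta\le\exp$, it follows that $v\le\tau+\eta$ on $\Sigma_\tau$.

Next let $z\in K_R$ lie on or above $\Sigma_\tau$, and put $z':=\alpha_z(8m\lambda)\in K_{R+1}$. The maximum of $\rho^{z'}$ on $\Sigma_\tau$ is at least $8m\lambda$. It is attained at an interior point $z''$ with $\vartheta<\vartheta_1$, where $H_\tau\ge-1/(8\lambda)$. For small $\lambda$ this forces $\Theta<1/2$ at $z''$, so
$$
\tau<\tilde v(z'')\le u(z')+\eta=u(z)+8m\lambda+\eta .
$$
These two bounds show that $K_R\subset O$ and prove (1). Statement (2) follows from $\dv\nu=H_\tau$, since $\beta(\vartheta)=0$ on $K_R$.

\emph{Proof of (3).} We have
\begin{equation}\label{dphi}
d\phi(V)=\Gamma(\nu,V)/N-1\ge0,\qquad d\phi(\nu)=1/N-\Gamma(\nu,V)\le d\phi(V).
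\end{equation}
A radial geodesic from $p$ meets $O$ in an interval, on which $\tau$ and $\zeta$ are bounded and nondecreasing. So Lemma~\ref{flux} gives $\int_O1/N\le\int_Od\tau(V)\le C$ and $\int_Od\zeta(V)\le C$.

Multiply (\ref{lapse}) by $1$, and also by $(N+\epsilon)^{1/4}-\epsilon^{1/4}$ with $\epsilon\to0$, and integrate over $\Sigma_\tau$. The boundary term has a good sign in the first case and vanishes in the second. Now integrate in $\tau$. Writing $DN$ for the gradient along the leaves, we obtain
$$
\int_O\bigl(|A|^2+N^{-7/4}|DN|^2\bigr)\le5\int_Ob\,(1/N-1)\le\frac C\lambda\int_Od\zeta(V)\le\frac C\lambda .
$$
Here we used $|(\log\Theta')'|\le1$ to replace $\tilde v$ by $v$. Finally $|\nabla\nu|\le|A|+|DN|/N$, and $\int_\cB N^{-1/4}\le C|\cB|^{3/4}$ by H\"older's inequality. The Cauchy--Schwarz inequality gives (3).
\end{proof}

\subsection{A Reference Field of Observers}\label{sec:field}

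For an observer field $X$ put
$$
\cD X:=\nabla X-a(v)(\mathrm{Id}+X^\flat\otimes X).
$$
This vanishes for $X=\partial/\partial t$ and $v=t$ in a warped product $-dt^2+f^2g_N$.

\begin{prop}\label{field}
If $\delta\le\lambda$ and $\lambda$ is small in terms of $n$ and $R$, there is a smooth observer field $T$ near $K_R$ such that, with $w:=\Gamma(T,U)+\Gamma(T,V)-2$,
$$
\int_{K_R\cap E_\lambda}|\cD T|\le C\lambda^{1/4},\qquad\int_{K_R\cap E_\lambda}w\le C\lambda^2 .
$$
\end{prop}

\begin{proof}
Put $W_R:=K_R\cap E_{R\lambda}$. There are Lipschitz functions $\chi^\pm$ with values in $[0,1]$, equal to $1$ on $W_R$ and supported in $W_{R'}$, such that for all observers $X$
\begin{equation}\label{cutoffs}
d\chi^+(X)\le C+\frac C\lambda\bigl(\Gamma(X,V)-1\bigr),\qquad
-d\chi^-(X)\le C+\frac C\lambda\bigl(\Gamma(X,U)-1\bigr).
\end{equation}
Indeed, let $y_i$ be the future tips of the cover of $K_R$, moved outward as in Lemma~\ref{energy}. Take for $\chi^+$ the product of nondecreasing cutoff functions of $\max_i\rho^{y_i}$ and of $v$, and a nonincreasing cutoff function of $e/\lambda$. The first factor is nonincreasing toward the future, and (\ref{de}) controls the third. The function $\chi^-$ is dual.

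Each step below uses the previous ones on a larger set $W_{R'}$. There are finitely many steps, so we apply Lemma~\ref{foliation} once, with a large enough index and with $\eta\le\lambda^2$, and write $W$ for any of these sets. By Lemma~\ref{energy},
\begin{equation}\label{small}
\lambda^{-1}\int_W\theta^2+\mu_V(W)\le C\lambda .
\end{equation}
Put $k_V:=\Gamma(\nu,V)-1$ and $k_U:=\Gamma(\nu,U)-1$.

\emph{Step 1.} On $W$ we have $-\eta\le\phi\le C\lambda$, and $k_V\le d\phi(V)$ by (\ref{dphi}). Lemma~\ref{flux} gives $\int_Wk_V\le C\lambda$. Then Lemma~\ref{foliation}(2) and (\ref{cutoffs}) give
$$
\lambda^{-1}\int\chi^+\zeta\le C+\int d\chi^+(\nu)\le C,\qquad\text{so}\qquad\int_W\zeta\le C\lambda .
$$

\emph{Step 2.} Let $\psi\ge0$ be Lipschitz. Integration by parts, with (\ref{mu}), (\ref{cutoffs}) and (\ref{small}), gives
$$
\int\chi^-d\psi(V)\le C\int_W\psi+C\lambda\sup_W\psi,\qquad\int\chi^-d\psi(U)\le C\int_W\psi .
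$$
Apply this to $\psi=\zeta$ and to $\psi=\phi+\eta$, which is at most $C\lambda\zeta+\eta$ on $W$. Since $d\phi(U)\ge k_U-\theta^2/2$, we find
\begin{equation}\label{step2}
\int_Wd\zeta(V)\le C\lambda,\qquad\int_W(k_V+k_U)\le C\lambda^2 .
\end{equation}

\emph{Step 3.} Test Lemma~\ref{foliation}(2) with $\chi^+\zeta$. By (\ref{dphi}) we have $d\zeta(\nu)\le d\zeta(V)$, so
$$
\lambda^{-1}\int\chi^+\zeta^2\le C\int_W\zeta+\int\zeta\,d\chi^+(\nu)+\int_Wd\zeta(V)\le C\lambda .
$$
Hence $|W\cap\{\phi\ge0\}|\le C\lambda^2$. On the other hand $\int_{\{\phi<0\}}k_V\le C\eta$ by Lemma~\ref{flux}. So for any given $\epsilon_0\in(0,1)$, the choice $\eta=\epsilon_0\lambda^2$ yields
\begin{equation}\label{step3}
|W\cap\{k_V>\epsilon_0\}|\le C\lambda^2 .
\end{equation}

\emph{Step 4.} Off the cut locus of $p$ put
$$
Y:=f(v)^2\bigl((n-1)a(v)-\dv V\bigr)+(n-1)\delta^2v+C_2\lambda ,
$$
with $C_2=C_2(n,R)$ so large that $Y\ge\lambda$. The Raychaudhuri equation and $a'+a^2=-\kappa^2$ give $dY(V)\ge f(v)^2|\cD V|^2$. Integrating $d\log Y$ along radial geodesics, we get from Lemma~\ref{flux} that $\int_{W\cap\{Y<1/\lambda\}}|\cD V|^2/Y\le C\log(1/\lambda)$. Also $\int_WY\le C\lambda$ by (\ref{small}). Therefore
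\begin{equation}\label{step4}
\int_{W\cap\{Y<1/\lambda\}}|\cD V|\le C\sqrt{\lambda\log(1/\lambda)},\qquad|W\cap\{Y\ge1/\lambda\}|\le C\lambda^2 .
\end{equation}

\emph{Step 5.} Choose a smooth $\chi$ with values in $[0,1]$, compactly supported in $\{Y<1/\lambda\}$ away from the cut locus, with $|W\cap\{\chi<1\}|\le C\lambda^2$. It does not depend on the foliation, so we may take $\epsilon_0$ so small that $\epsilon_0^{1/2}|d\chi|_V\le1$. Let $k$ be a smooth cutoff function equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Define $T$ by normalizing
$$
\nu+\chi\,k(k_V/\epsilon_0)(V-\nu).
$$
A convex combination of observers has length at least one. So $w\le k_V+k_U+\theta^2/2$, and the second estimate of the proposition follows from (\ref{small}) and (\ref{step2}).

Where $k_V\le2\epsilon_0$ the norms of $\nu$, $V$ and $T$ are comparable, $|V-\nu|\le C\epsilon_0^{1/2}$, and $|dk_V|\le C\epsilon_0^{1/2}(|\nabla\nu|+|\nabla V|)$. Hence everywhere on $W$
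$$
|\cD T|\le C\bigl(1+|\nabla\nu|+1_{\{Y<1/\lambda\}}|\cD V|\bigr).
$$
Off the set $\cB:=W\cap(\{\chi<1\}\cup\{k_V>\epsilon_0\})$ we have $T=V$, and so $\cD T=\cD V$ almost everywhere. By (\ref{step3}), $|\cB|\le C\lambda^2$, so Lemma~\ref{foliation}(3) gives $\int_\cB|\nabla\nu|\le C\lambda^{1/4}$. With (\ref{step4}) this proves the first estimate.
\end{proof}

Along a timelike geodesic $\sigma$ write
$$
\Gamma_\sigma:=\Gamma(T,\sigma'),\qquad P:=f(v)(\Gamma_\sigma^2-1)^{1/2}.
$$
In a warped product $P$ is the conserved spatial momentum.

\begin{lemma}\label{along}
Let $s\ge\delta$ and $K\ge2$, let $\lambda:=Ks$ be small, and let $T$ be as in Proposition~\ref{field}. Let $\omega$ be the function $\log(\lambda/e)/\log K$ truncated to $[0,1]$. There is a function $F\ge0$ on $K_R$ with $F\ge w+|V-T|_T$ on $E_\lambda$ and
$$
\int_{K_R}F\le C\epsilon,\qquad\epsilon:=(Ks)^{1/4}+K^2s+(\log K)^{-1/2},
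$$
such that $\bigl|\bigl(\omega/\sqrt{1+P^2}\bigr)'\bigr|\le F$ along all timelike geodesics in $K_R$.
\end{lemma}

\begin{proof}
We have $|\sigma'|_T^2\le2\Gamma_\sigma^2$, $|V-T|_T\le2(w+\sqrt w)$ and $|U-V|_T\le\theta+2w$. Hence
$$
\Gamma_\sigma'=-a(v)(\Gamma_\sigma^2-1)+O(\Gamma_\sigma^2|\cD T|),\qquad v'=\Gamma_\sigma+O(\Gamma_\sigma|V-T|_T),
$$
and $|e'|\le C\Gamma_\sigma(\theta+w)$. The main terms cancel in $(P^2)'$, and $\sqrt{1+P^2}$ is comparable to $\Gamma_\sigma$. So we may take
$$
F:=C\,1_{E_\lambda}\bigl(|\cD T|+w+\sqrt w\bigr)+C\,1_{\{s<e<\lambda\}}\frac{\theta+w}{e\log K},
$$
with $F:=\infty$ on the cut loci of $p$ and $q$. Summing Lemma~\ref{energy} over dyadic levels gives $\int_{K_R\cap\{s<e<\lambda\}}\theta^2/e^2\le C\log K$. The bound on $\int F$ follows from this and Proposition~\ref{field}.
\end{proof}

\subsection{Proof of the Maximum Principle}\label{sec:proof}

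We first show that smallness of the excess spreads from any set of definite volume.

\begin{prop}\label{spread}
For each $b>0$ there are $K\ge2$ and $s_1>0$, depending only on $n,R,b$, such that for $\delta\le s\le s_1$
$$
\min\bigl(|K_R\cap E_s|,\ |K_R\setminus E_{Ks}|\bigr)\le b .
$$
\end{prop}

\begin{proof}
Let $K_{R'}$ contain the tips of the cover of $K_R$ and put $h=h_{R'}$. We use Lemma~\ref{along} on $K_{R'+3}$. Call $A,A'\subset K_{R'+2}$ separated if all of one lies to the future of all of the other, at distance at least $h$.

Let $\sigma$ be a maximal geodesic between $x\in A\cap E_s$ and $y\in A'\setminus E_{Ks}$. Then $\omega(x)=1$ and $\omega(y)=0$, so $\int_\sigma F\ge1/\Gamma_\sigma(x)$. If $w(x)\le1$, then $\Gamma_\sigma(x)\le4\Gamma(V,\sigma')(x)$. The integral of the last quantity over all pairs is at most $C$, by Lemma~\ref{flux}(1) or its dual, applied at $y$. So the pairs with $\Gamma_\sigma(x)>\epsilon^{-1/2}$ have measure at most $C\epsilon^{1/2}$. By Lemma~\ref{flux}(2) so do the others. Thus
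\begin{equation}\label{pairs}
|A\cap E_s|\,|A'\setminus E_{Ks}|\le C\epsilon^{1/2}.
\end{equation}

A diamond $J(x,y)$ of the cover is separated from the diamond $P^+(y)$ of (\ref{Ppm}), and $P^-(z)$ is separated from $P^+(z')$ when $z\le z'$. So any two diamonds of the cover are joined by a sequence of at most $C$ successively separated diamonds, the intermediate ones having volume at least $1/C$. If $|K_R\cap E_s|>b$, some diamond of the cover meets $E_s$ in volume at least $b/C$. Apply (\ref{pairs}) along the sequences starting there, at the levels $s,Ks,K^2s,\dots$. All the numbers $\epsilon$ that occur are as small as we please if $K$ is large and then $s$ is small. This gives $|K_R\setminus E_{K^Cs}|\le b$.
\end{proof}

Call a sequence of setups and numbers $s$ {\bf tight} if $\delta\le s\to0$, $\Delta\to0$, and $|K_{R_0}\cap E_s|$ is bounded away from zero for some fixed $R_0$. We suppress the index. Statements refer to all late terms, and $o(1)$ is a quantity tending to zero along the sequence.

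For a tight sequence and any fixed $R$, Proposition~\ref{spread} gives $|K_{R+1}\setminus E_{s^{9/10}}|=o(1)$. Apply Lemma~\ref{along} on $K_{R+1}$, with $s^{9/10}$ in place of $s$ and $\lambda=s^{4/5}$, and add to $F$ the indicator function of $K_{R+1}\setminus E_{s^{9/10}}$. Then
\begin{equation}\label{tight}
\epsilon_1:=s+\Bigl(\int_{K_{R+1}} F\Bigr)^{1/2}=o(1),\qquad\int_{K_{R+1}\cap E_\lambda}w=o(s).
\end{equation}
Call a timelike geodesic $\sigma$ in $K_{R+1}$ {\bf good} if $\int_\sigma F\le2\epsilon_1$.

\begin{lemma}\label{good}
For a tight sequence and fixed $R$ and $h>0$ the following statements, and their time duals, hold.
\begin{enumerate}
\item $\sigma_{xy}$ is good for all pairs $x\ll y$ in $K_R$ outside a set of measure $o(1)$.
\item A good geodesic of length at least $h/2$ lies in $E_\lambda$. Along it $\Gamma_\sigma\le C_h$, the oscillation of $P$ is $o(1)$, and $\int_\sigma|v'-\Gamma_\sigma|=o(1)$.
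\item For each $x\in K_R$ there is a set $\cB_x\subset S_R\cap\{\rho_x\ge h\}$, a union of final segments $r\ge r_0(\xi)$ of radial geodesics in $S_R$, with
\begin{equation}\label{badflux}
\int\cJ(r_0(\xi),\xi)\,d\xi=o(1),
\end{equation}
such that $\Gamma(T,Z_x)\le C_h$ at almost all other points $z$ of $S_R\cap\{\rho_x\ge h\}$. For $x$ outside a set of volume $o(1)$ we can also arrange that $\sigma_{xz}$ is good for these $z$.
\item $\int_{\cB_x}\Gamma(Z_x,Z)=o(1)$ for $Z=Z_y$ or $Z^y$, uniformly in $y\in K_R$. The integrand is taken to be zero where $Z$ is undefined.
\end{enumerate}
\end{lemma}

\begin{proof}
Statement (1) follows from Lemma~\ref{flux}(2).

For (2), note that $\int_\sigma\Gamma(V,\sigma')\le C$. So there is a point of $\sigma$ where $\Gamma(V,\sigma')\le C_h$ and $F<1$. There $\omega=1$ and $w<1$, and hence $\omega/\sqrt{1+P^2}\ge1/C_h$. By Lemma~\ref{along} this quantity varies by $o(1)$ along $\sigma$. Thus $\omega>0$ and $\Gamma_\sigma\le C_h$ throughout. The formulas in the proof of that lemma now give $|(P^2)'|+|v'-\Gamma_\sigma|\le C_hF$.

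For (3), let $r_0(\xi)$ be the infimum of the $r\ge h$ with $\int_{h/2}^rF>\epsilon_1$, and omit $\xi$ if there are none. Since $\cJ(r_0)\le C_h\cJ(r)$ on $[h/2,r_0]$, the integral in (\ref{badflux}) is at most $C_h\epsilon_1^{-1}\int F=o(1)$. The bound on $\Gamma(T,Z_x)$ follows from (2). For the last claim, reset $r_0:=h$ on the radial geodesics that reach $r=h$ and have $\int_0^{h/2}F>\epsilon_1$. This adds at most $C_h$ times the volume of $\{z\in S_R:h/2\le\rho_x(z)\le h,\ \int_{\sigma_{xz}}F>\epsilon_1\}$. By the argument for Lemma~\ref{flux}(2), the integral of that volume over $x$ is $o(1)$.

Statement (4) follows from (\ref{badflux}), (\ref{bishop}) and (\ref{sym}).
\end{proof}

We say that an inequality holds on half of a set if it holds on a subset of at least half its volume.

\begin{lemma}[Growth lemma]\label{growth}
There are $Q>1$ and $s_0\in(0,1)$, depending only on $n$, with the following property. Let $s,\Delta\le s_0$ and $\delta\le s_0s$. If $e\le s/Q$ on half of $B_{1/Q^2}$, then $e\le s$ on half of $B_1$.
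\end{lemma}

\begin{proof}
Let $b=b(n)<1/4$ be a small constant to be fixed, and let $K$ be given by Proposition~\ref{spread} for $b$ and $R=3$. We fix $Q$ at the end. If no $s_0$ works, there is a sequence of counterexamples with $s,\Delta,\delta/s\to0$. It is tight by Lemma~\ref{cover}. Since $|B_1\setminus E_s|>1/2$, we have $|K_3\cap E_{s/K}|\le b$.

Let $\rho_-:=d(\gamma(-t_2),\cdot)$ and $\rho_+:=d(\cdot,\gamma(t_2))$. Both are at least $1/5$ on $B_1$. Let $Z_\pm$ be their observer fields, and $\cB_\pm$ the sets of Lemma~\ref{good}(3) for $R=5$ and $h=1/10$. For $j\ge0$ put $r_j:=(2-2^{-j})/10$, $l_j:=2^{-j}s/K$ and
$$
D_j:=\{e<l_j,\ \rho_->r_j,\ \rho_+>r_j\},
$$
so that $|D_j|\le b$. We claim that for each fixed $j$
\begin{equation}\label{DG}
|D_{j+1}|\le C2^j|D_j|^{1+1/(m+1)}+o(1),\qquad C=C(n).
\end{equation}
Let $\psi:=(l_j-e)^+$ and $\chi:=k(\rho_-)k(\rho_+)$, where $k$ rises smoothly from $0$ to $1$ on $[r_j,r_{j+1}]$ with $k'\le C2^j$.

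\emph{The energy inequality.} Testing (\ref{boxe}) with $\chi^2\psi$ gives
$$
\int_{D_j}\chi^2\theta^2\le Cl_j^2|D_j|+o(s^2)+\frac12\sum_\pm\Bigl|\int(k^2)'(\rho_\pm)\,k^2(\rho_\mp)\,d(\psi^2)(Z_\pm)\Bigr| .
$$
Off $\cB_\pm$ we have $|d\psi(Z_\pm)|\le C(\theta+w)$, so this part of the last integral is at most $C2^jl_j\int_{D_j}\chi(\theta+w)$. On $\cB_\pm$ we integrate by parts along each radial segment. The functions $\rho_\mp$ and $\cJ/r^m$ are monotone there. So the weight $(k^2)'(r)k^2(\rho_\mp)\cJ$ has supremum and total variation at most $C(n,j)\cJ(r_0(\xi),\xi)$. By (\ref{badflux}) this part is $o(s^2)$. Using (\ref{tight}) and absorbing, we get
\begin{equation}\label{cacc}
\int_{D_j}\chi^2\theta^2\le C4^jl_j^2|D_j|+o(s^2).
\end{equation}

\emph{The gain in volume.} Let $A:=J(\gamma(t_3),\gamma(t_4))$ and define $t$ by $t^{m+1}=2|D_j|/|A|$. Then $t\le1/2$ if $b$ is small. For each $x\in D_{j+1}$, (\ref{contract}) shows that $\sigma_{xy}(t)\notin D_j$ for half of the $y\in A$. For such pairs $\chi\psi$ drops from at least $l_j/2$ to $0$ along $\sigma_{xy}|_{[0,t]}$. Discard the pairs for which $\sigma_{xy}$ is not good, integrate over the others, and use the dual of (\ref{contract}). This gives
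$$
l_j|D_{j+1}|\le Ct\sup_{y\in A}\int_{D_j\cap\{\Gamma(T,Z^y)\le C\}}|d(\chi\psi)(Z^y)|+o(s).
$$
The integrand is at most $C\chi(\theta+w)+C2^jl_j\sum_\pm\Gamma(Z_\pm,Z^y)$. On the domain of integration $\Gamma(Z_\pm,Z^y)\le C$ off $\cB_\pm$, and its integral over $\cB_\pm$ is $o(1)$ by Lemma~\ref{good}(4). With (\ref{cacc}) and (\ref{tight}) this proves (\ref{DG}).

If $b$ is small enough, (\ref{DG}) and induction give $\limsup|D_j|\le b^{\,\beta^j}$ with $\beta=1+1/(2m+2)$. Take $Q=2^{j+1}K$. Then $D_j$ contains half of $B_{1/Q^2}$, so $|D_j|\ge C^{-1}Q^{-4m-4}$ by Lemma~\ref{cover}. For $j=j(n)$ large the two bounds are incompatible. This fixes $Q$ and completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:max}]
Replacing $g$ by $r^{-2}g$ turns $\kappa,\delta,\Delta,e,B_r$ into $\kappa r,\delta r,\Delta/r,e/r,B_1$. Put $A:=m/s_0$.

First let $\Delta=0$, with $\delta>0$ arbitrary. We claim that
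\begin{equation}\label{claim}
e\le A\delta r^2\ \text{ on half of }B_r\qquad\text{whenever }\kappa r\le1\text{ and }A\delta r\le s_0 .
\end{equation}
Now $\gamma$ is a maximal geodesic, so $e$ is smooth near $\gamma(0)$. It is nonnegative and vanishes on $\gamma$. Its Hessian at $\gamma(0)$ is therefore nonnegative and annihilates $\gamma'$, and by (\ref{secvar}) its trace is at most $m\delta$. Hence (\ref{claim}) holds for all sufficiently small $r$, depending on the spacetime. The rescaled growth lemma, with $s=A\delta r$, passes from $r/Q^2$ to $r$. This proves (\ref{claim}).

Now let $\Delta>0$ and $\delta$ be small. Put $r_0:=(2A/s_0)^2\Delta$ and $\ell:=Ar_0^2/\Delta$. Both are fixed multiples of $\Delta$. Replace $\gamma|_{[-\ell,\ell]}$ by a maximal geodesic with the same ends. Parameterize it with speed at least one, so that it has unit speed on $[-\ell/2,\ell/2]$ and its midpoint is at $0$. This is again a setup, with the same $\kappa,\delta,\Delta$ and $e$.

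By the reverse triangle inequality $e\le e'+\Delta$, where $e'$ is the excess of the short geodesic. That geodesic by itself is a setup with parameters $0,\delta',0$, where $\delta\le\delta'\le1/\ell$. Applying (\ref{claim}) to it with $r=t_{r_0}$, we get $e\le2\Delta$ on half of $B_{r_0}$. Put $s(r):=A(\delta r+\sqrt{\Delta/r})$. Then $2\Delta\le r_0s(r_0)$, $s(r)\le s_0$ on $[r_0,1]$, and $s(r/Q^2)\le Qs(r)$. So the growth lemma shows inductively that $e\le rs(r)$ on half of $B_r$ for all $r=Q^{2i}r_0\le1$. For the last such $r$ the diamond $B_r$ is that of the original curve.

In both cases $e\le A(\delta+\sqrt\Delta)$ on a subset of $B_1$ of volume at least $1/C(n)$. Proposition~\ref{spread} now proves the theorem, and even the same bound on $K_R$.
\end{proof}

\section{Applications to Almost Splitting Theorems}

\subsection{Statement of Results}

In this section $\kappa=0$ and $I:=\R$, or $\kappa=1$ and $I:=(-\pi/2,\pi/2)$. The conformal time $\hat t:=\int_0^t1/f$ maps $I$ onto $\R$. The {\bf model} is the surface $I\times\R$ with metric $-dt^2+f(t)^2dx^2$. Let $\bd(t,t',D)$ be its Lorentzian distance from $(t,0)$ to $(t',D)$, where $D\ge0$. This is positive exactly when $D<\hat t'-\hat t$, and then
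\begin{equation}\label{model}
\begin{aligned}
\bd^2&=(t'-t)^2-D^2&&(\kappa=0),\\
\cos\bd&=\sin t\sin t'+\cos t\cos t'\cosh D&&(\kappa=1).
\end{aligned}
\end{equation}

\begin{definition}
Let $(X,D,o)$ be a pointed geodesic metric space. The {\bf warped product} $I\times_fX$ is the set $I\times X$ with the Lorentzian distance
$$
d_X\bigl((t,\xi),(t',\xi')\bigr):=\bd\bigl(t,t',D(\xi,\xi')\bigr).
$$
Its diamond with tips $(\pm t_R,o)$ is $B_R^X:=\{(t,\xi):|\hat t|+D(o,\xi)\le\hat t_R\}$. Hausdorff distances in $I\times X$ refer to the metric $|t-t'|+D$.~\qed
\end{definition}

\begin{thm}[Almost splitting theorem]\label{thm:split}
Given $n$, $R\ge1$ and $\e>0$ there are $\eta,\delta_0>0$ such that the following holds for every setup with $\kappa\in\{0,1\}$ and $\delta,\Delta\le\delta_0$. Let $G:=\{x\in B_R:e(x)\le\eta\}$.
\begin{enumerate}
\item $G$ contains $\gamma([-t_R,t_R])$, and $\vol(B_R\setminus G)\le\e\vol(B_R)$.
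\item Every causal curve in $B_R$ spends proper time at most $\e$ outside $G$.
\item There are a proper geodesic space $(X,D,o)$ and a map $\Pi:G\to X$, equal to $o$ on $\gamma$, such that $\Phi:=(v,\Pi):G\to I\times_fX$ satisfies
$$
\bigl|d(x,y)-d_X(\Phi(x),\Phi(y))\bigr|\le\e\qquad\text{for all }x,y\in G,
$$
and $\Phi(G)$ is within Hausdorff distance $\e$ of $B_R^X$.
\end{enumerate}
\end{thm}

\begin{remark}
For $\kappa=0$ the hypotheses are those of Cheeger and Colding \cite{CC}: almost nonnegative Ricci curvature and a long, almost maximizing curve. Statement (3) implies that $G$ and $B_R^X$ are close in the Lorentzian Gromov--Hausdorff distance of \cite{MS}. By the example in \cite{GGMOWZ} this would be false with $B_R$ in place of $G$. Our proof gives no explicit value of $\delta_0$, and we make no claim about the curvature of $X$.~\qed
\end{remark}

\begin{cor}[Almost maximal diameter theorem]\label{cor:warp}
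Given $n$, $R\ge1$ and $\e>0$ there is $L_0<\pi/2$ with the following property. Let $(M,g)$ be globally hyperbolic with $\Ric\ge n-1$ on timelike unit vectors, and let $\gamma:[-L,L]\to M$ be any future directed unit speed timelike curve with $L\ge L_0$. Then, for $\gamma|_{[-L_0,L_0]}$, the conclusions of Theorem~\ref{thm:split} hold with the warped product $(-\pi/2,\pi/2)\times_{\cos}X$.
\end{cor}

\subsection{Proofs}

\subsubsection{A three point inequality}

For $0\le\rho\le t'-t$ let $\br(t,t',\rho)\in[0,\hat t'-\hat t]$ be the solution $D$ of $\bd(t,t',D)=\rho$. By (\ref{model}), $\br^2$ is a smooth function of $t,t'$ and $\rho^2$, and $\br(t,t',0)=\hat t'-\hat t$. For $x,y\in S_R$ with $v(x)\le v(y)$ put
$$
r(x,y):=\br\bigl(v(x),v(y),d(x,y)\bigr).
$$
In a warped product this is the distance between the projections to $X$, truncated at $\hat v(y)-\hat v(x)$. It therefore satisfies
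\begin{align}
\bigl|r(x,y)-\min\{r(x,z),\hat v(y)-\hat v(x)\}\bigr|&\le r(y,z)&&\text{if }v(x)<v(y),\ d(y,z)>0,\label{three}\\
\bigl|r(y,z)-\min\{r(x,z),\hat v(z)-\hat v(y)\}\bigr|&\le r(x,y)&&\text{if }d(x,y)>0,\ v(y)<v(z).\label{threedual}
\end{align}
We show that these inequalities almost hold for most triples. As in \cite{CC}, this is done by integrating along geodesics on which the derivative of the reference field is controlled.

\begin{lemma}\label{triples}
Consider a tight sequence and fix $R$ and $h>0$. Outside a set of triples in $K_R^3$ of measure $o(1)$, the inequality (\ref{three}) holds up to an error $Ch+o(1)$ when $d(y,z)\ge h$, and so does (\ref{threedual}) when $d(x,y)\ge h$.
\end{lemma}

\begin{proof}
The timelike geodesics of the model are maximizing, and they solve $t'=(1+P^2/f^2)^{1/2}$, $x'=P/f^2$ with $P$ constant. Let $\sigma$ be a good maximal geodesic of length at least $h$, from $y$ to $z$. By Lemma~\ref{good}(2) and Gronwall's inequality, $v\circ\sigma$ and $\Gamma_\sigma$ are uniformly within $o(1)$ of $t$ and $t'$ along a model geodesic of the same length. In particular
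\begin{equation}\label{length}
r(y,z)=\int_\sigma P/f(v)^2+o(1).
\end{equation}

Let $x$ be a point for which the last claim of Lemma~\ref{good}(3) holds. On $S_R\cap\{v\ge v(x)\}$ put
$$
\psi:=\Psi(v,\rho_x),\qquad\Psi(t,\rho):=\bigl(\br(v(x),t,\rho)^2+C_3^2h^2\bigr)^{1/2}.
$$
Here $C_3=C_3(R)$ is so large that $\psi\ge\hat v-\hat v(x)$ wherever $\rho_x\le h$. We have $|\psi-r(x,\cdot)|\le C_3h$ and $-\nabla\psi=\Psi_tV+\Psi_\rho Z_x$, with $|\Psi_t|,|\Psi_\rho|\le C_h$.

In the model the corresponding function depends only on the spatial coordinate. Its gradient is orthogonal to $\partial/\partial t$ and has length at most $1/f$. At a point with $\rho_x\ge h$ outside $\cB_x$ the geodesic from $x$ is good, so $v$, $\rho_x$ and $\Gamma(T,Z_x)$ are within $o(1)$ of values that occur together in the model. Hence the component of $\Psi_tT+\Psi_\rho Z_x$ along $T$ is $o(1)$, and its orthogonal component has length at most $1/f(v)+o(1)$. Since $|V-T|_T\le F$ on $\sigma$, we get on the part of $\sigma$ where $\rho_x\ge h$
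$$
|d\psi(\sigma')|\le P/f(v)^2+o(1)+C_hF+C_h1_{\cB_x}\Gamma(Z_x,\sigma').
$$
Now $\sigma'=Z^z=Z_y$. By Lemma~\ref{good}(4), and (\ref{contract}) and its dual applied to the two halves of $\sigma$, the integral of the last term along $\sigma$ is $o(1)$ for all pairs $(y,z)$ outside a set of measure $o(1)$.

The function $\min\{\psi,\hat v(y)-\hat v(x)\}$ is constant on the part of $\sigma$ where $\rho_x\le h$. So by (\ref{length}) its total variation along $\sigma$ is at most $r(y,z)+o(1)$. This is (\ref{three}) with the stated error. The same argument with $\rho^z$ in place of $\rho_x$ gives (\ref{threedual}).
\end{proof}

\subsubsection{The limit of a sequence of setups}

Consider setups $M_j$ with the same $n$ and $\kappa$ and with $\delta_j,\Delta_j\to0$. By Theorem~\ref{thm:max} the sequence is tight for suitable $s_j$. By Lemma~\ref{cover}, the excess is then $o(1)$ on most of every diamond of definite height with tips in $K_R$.

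Fix a nonprincipal ultrafilter. Limits, and the words ``for most $j$'', refer to it. Let $\cG$ be the set of sequences $x=(x_j)$ such that $\lim e(x_j)=0$ and, for some $R$, $x_j\in K_R$ for most $j$. Define $v$, $d$ and $r$ on $\cG$ by taking limits.

\begin{lemma}\label{exact}
The inequalities (\ref{three}) and (\ref{threedual}) hold on $\cG$.
\end{lemma}

\begin{proof}
Let $x,y,z\in\cG$ be as in (\ref{three}) and let $h$ be small. In each $M_j$ choose
$$
x^-\in J(\alpha_x(-2h),\alpha_x(-h)),\qquad x^+\in J(\alpha_x(h),\alpha_x(2h)),
$$
and likewise $y^\pm$ and $z^\pm$. These diamonds have volumes bounded away from zero. So we can choose the six points in $\cG$, with no triple among them in the exceptional set of Lemma~\ref{triples}. Note that $v(x^\pm)=v(x)+O(h)$, $d(x^-,x^+)\ge2h$ and $r(x^-,x^+)=O(h)$, and similarly for $y$ and $z$.

Apply Lemma~\ref{triples} to $(x^\pm,y^-,y^+)$ and $(x^-,x^+,y^\pm)$. It shows that the four numbers $r(x^\pm,y^\pm)$ differ by $O(h)$. Since
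$$
d(x^+,y^-)\le d(x,y)\le d(x^-,y^+)
$$
and $\bd$ and $\br$ are continuous, all four tend to $r(x,y)$ as $h\to0$. The same holds for the pairs $(y,z)$ and $(x,z)$. Now apply Lemma~\ref{triples} to $(x^-,y^-,z^+)$ and let $h\to0$. The proof of (\ref{threedual}) is the same.
\end{proof}

A {\bf line} is a map $\alpha:I\to\cG$ with $v(\alpha(t))=t$ and $d(\alpha(t),\alpha(t'))=t'-t$ for $t<t'$. The curves $\gamma_j$ define a line $o$. Every $x\in\cG$ lies on a line, obtained from the curves $\alpha_{x_j}$ by shifting the parameter.

\begin{prop}\label{limit}
There is a finite pseudometric $D$ on the set of lines such that
\begin{equation}\label{pyth}
d(\alpha(t),\beta(t'))=\bd\bigl(t,t',D(\alpha,\beta)\bigr).
\end{equation}
The completion $X$ of the associated metric space is proper and geodesic.
\end{prop}

\begin{proof}
Along a line $r$ vanishes. So (\ref{three}), with $y$ and $z$ on $\beta$, shows that $r(\alpha(t),\beta(t'))$ is the minimum of $\hat t'-\hat t$ and a number in $[0,\infty]$ independent of $t'$. By (\ref{threedual}) this number is also independent of $t$. Call it $D(\alpha,\beta)$. This gives (\ref{pyth}).

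Suppose $D(\beta,\beta')<\infty$. Apply (\ref{three}) with $y$ on $\beta$, $z$ on $\beta'$ and $x=\alpha(t)$, and let $\hat t\to-\infty$. We get
$$
D(\alpha,\beta')\le D(\alpha,\beta)+D(\beta,\beta'),\qquad D(\alpha,\beta)\le D(\alpha,\beta')+D(\beta,\beta').
$$
The first is the triangle inequality. The second, with $\alpha=\beta'$, gives symmetry. Two lines through one point have $D=0$, by (\ref{pyth}) and the reverse triangle inequality. So each $x\in\cG$ has a well defined class $\Pi(x)$.

If $d(x,y)>0$, then $D(\Pi(x),\Pi(y))<\infty$. Given $x\in\cG$, take chains $z_0,\dots,z_k$ from $\gamma_j(0)$ to $x_j$. Their length and causal pattern are the same for most $j$. Choose points $z_i^\pm$ of $\cG$ in the diamonds $P^\pm(z_i)$. Then $d(z_i^-,z_{i'}^+)>0$ whenever $z_i\le z_{i'}$, and also $d(z_0,z_0^+)>0$ and $d(x,z_k^+)>0$. Hence $D(o,\Pi(x))<\infty$.

For all lines $\alpha$ in a given ball about $o$ and small $h$, the diamonds $J(\alpha_j(0),\alpha_j(h))$ lie in a fixed $B_R$ for most $j$. By (\ref{pyth}), two of them are disjoint for most $j$ if the lines are more than $Ch$ apart. So Lemma~\ref{cover} shows that balls are totally bounded, and $X$ is proper.

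Given lines $\alpha,\beta$, choose $t$ with $\hat t>D(\alpha,\beta)$. By Lemma~\ref{good}(1), for small $h$ there are good maximal geodesics of definite length from $J(\alpha_j(0),\alpha_j(h))$ to $J(\beta_j(t),\beta_j(t+h))$. By Lemma~\ref{good}(2) they define a curve in $\cG$. By (\ref{length}), applied to subsegments, its image under $\Pi$ is a shortest path. The ends of this path are within $Ch$ of $\alpha$ and $\beta$. As $X$ is proper, it is geodesic.
\end{proof}

\subsubsection{Proof of Theorem~\ref{thm:split}}

Suppose that no $\eta$ and $\delta_0$ give (3). Then there are counterexamples $M_j$ with a fixed $\kappa$, with $\eta_j=1/j$, and with $\delta_j+\sqrt{\Delta_j}\le1/j^2$. Let $X$ be the space of Proposition~\ref{limit}. Every sequence $x_j\in G_j$ defines a point $x\in\cG$, and $(v(x),\Pi(x))\in B_R^X$ by (\ref{pyth}).

For small $h$ choose lines $\alpha^1=o,\dots,\alpha^k$ that form an $h$-net of the closed ball of radius $\hat t_R$ about $o$. Fix $t_*$ with $\hat t_*<-3\hat t_R$. Define $\Pi_j:G_j\to X$ to be $o$ on $\gamma_j$, and at any other point $x$ to be an $\alpha^i$ that minimizes $r(\alpha^i_j(t_*),x)$. For any sequence $x_j\in G_j$ we have
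$$
\lim r(\alpha_j^i(t_*),x_j)=D(\alpha^i,\Pi(x)).
$$
So $\Pi_j(x_j)$ is within $h$ of $\Pi(x)$ for most $j$. Apply this, (\ref{pyth}) and the uniform continuity of $\bd$ on compact sets to sequences along which the errors are almost maximal. If $h$ is small, it follows that for most $j$ the map $\Phi_j=(v,\Pi_j)$ distorts $d$ by less than $\e$, and its image lies within $\e$ of $B_R^X$.

Conversely, $B_R^X$ has a finite $\e/2$-net of points $(t,\alpha)$, where $\alpha$ is a line and $|\hat t|+D(o,\alpha)<\hat t_R$. For small $h$ and most $j$ the diamond $J(\alpha_j(t),\alpha_j(t+h))$ lies in $B_R$. By Theorem~\ref{thm:max} and Lemma~\ref{cover} it contains a point of $G_j$, and the image of this point is within $Ch$ of $(t,\alpha)$. So (3) holds for most $j$, a contradiction.

Now keep $\eta$ fixed and decrease $\delta_0$. Statement (1) follows from Theorem~\ref{thm:max} and the bound $e\le\Delta$ on $\gamma$. For (2), cut the curve into consecutive arcs of proper time $h$ and at most one shorter arc. The function $u+v$ increases by more than $\eta/2$ on at most $C/\eta$ of them. Consider any other arc of proper time $h$, from $x$ to $y$. If $\delta_0$ is small in terms of $h$ and $\eta$, then $J(x,y)$ contains a point $z$ with $e(z)\le\eta/2$. Since $u(x)\le u(z)$ and $v(z)\le v(y)$, on the whole arc
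$$
e\le u(y)-v(x)\le\bigl(u(y)-u(x)\bigr)+e(z)+\bigl(v(y)-v(x)\bigr)\le\eta .
$$
So the proper time spent outside $G$ is at most $(C/\eta+1)h$. This is at most $\e$ for small $h$.~\qed

\subsubsection{Proof of Corollary~\ref{cor:warp}}

The curve $\gamma|_{[-L_0,L_0]}$ gives a setup with $\kappa=1$ and $\delta=\cot L_0$. By the Lorentzian Myers theorem \cite[Chapter~11]{BEE} we have $d\le\pi$ on $M\times M$, so $\Delta\le\pi-2L_0$. Both $\delta$ and $\Delta$ tend to zero as $L_0\nearrow\pi/2$, and Theorem~\ref{thm:split} applies.~\qed

\end{document}
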